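\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}\newcommand{\cP}{\mathcal P}

\title[Higher rank Anosov actions and the first Betti number]{On the first Betti number and the classification of higher rank Anosov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth $\ZZ^k$ actions, $k\ge2$, on arbitrary closed manifolds, all of whose nontrivial elements are transitive Anosov diffeomorphisms. We reduce the Katok--Spatzier conjecture for these actions to the assertion that some finite cover of the manifold has positive first Betti number. In particular, the conjecture holds on every aspherical manifold whose fundamental group is locally virtually indicable. We assume nothing about the Lyapunov spectrum and require no invariant volume or geometric structure.
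\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every known Anosov diffeomorphism is topologically conjugate to an affine map of an infranilmanifold. Whether there are others is an old open problem. For a single map the conjugacy is usually not differentiable. Commuting Anosov maps are much more rigid, as the local rigidity theorem of Katok and Spatzier \cite{KatSp} shows, and the following is expected.

\medskip\noindent\textbf{Katok--Spatzier conjecture.} \emph{A smooth Anosov $\ZZ^k$ action, $k\ge2$, which has no rank one factor on any finite cover is smoothly conjugate to an affine action on an infranilmanifold.}
\medskip

If the manifold is known to be an infranilmanifold, this is a theorem of Rodriguez Hertz and Wang \cite{RW}, following Fisher, Kalinin and Spatzier \cite{FKS}. Both proofs begin with the Franks--Manning conjugacy \cite{Fr,Ma}. On other manifolds there is no model to begin with, and the known results \cite{KSp,KS06,KS07,DX,SV,DSVX} build one under hypotheses of the following kinds:
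\begin{itemize}
\item the coarse Lyapunov distributions are one-dimensional, or carry conformal structures;
\item no two Lyapunov exponents are negatively proportional (the TNS condition), or the Lyapunov hyperplanes have dense orbits;
\item the exponents are non-resonant or pinched, or the coarse Lyapunov foliations are jointly integrable.
\end{itemize}
The closest to our setting is the work of Damjanovi\'c and Xu \cite{DX}, who removed the conformality hypothesis for TNS actions and kept one of the third kind. For volume preserving actions of higher rank lattices, where cocycle superrigidity is available, see the recent classification by Lee and Maldonado \cite{LM}.

We use the convention of \cite{DX}: an action is \emph{totally Anosov} if all of its nontrivial elements are Anosov. The conjecture predicts that every such action is affine. We make none of the three kinds of hypothesis, and show that the only possible obstruction lies in the fundamental group. A group is \emph{locally virtually indicable} if every infinite finitely generated subgroup has a finite index subgroup which maps onto $\ZZ$.

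\begin{maintheorem}\label{A}
Let $\alpha$ be a transitive totally Anosov $\ZZ^k$ action, $k\geq 2$, on a closed manifold $M$. Then $\alpha$ is smoothly conjugate to an affine action on an infranilmanifold if and only if $M$ is aspherical and $\pi_1(M)$ is locally virtually indicable.
\end{maintheorem}

This class of groups is closed under subgroups and extensions. It contains the virtually solvable groups, the bi-orderable groups and the virtually special groups, and hence also the fundamental groups of iterated surface bundles. For obstructions to a single Anosov diffeomorphism on particular aspherical manifolds, see \cite{Hi,GL}.

Theorem \ref{A} comes from a dichotomy which holds on every manifold.

\begin{maintheorem}\label{B}
Let $\alpha$ be a transitive totally Anosov $\ZZ^k$ action, $k\geq 2$, on a closed manifold $M$. Either $\alpha$ is smoothly conjugate to an affine action on an infranilmanifold, or there is a closed manifold $F$ of positive dimension such that
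\begin{enumerate}
\item $F$ carries a transitive totally Anosov $\ZZ^k$ action;
\item $\pi_1(F)$ embeds in $\pi_1(M)$, and $\pi_i(F)\cong\pi_i(M)$ for $i\geq2$;
\item every finite cover of $F$ has first Betti number zero.
\end{enumerate}
\end{maintheorem}

We do not exclude the second alternative, so the full conjecture remains open. What is left of it, for transitive totally Anosov actions, is to produce one nonzero class in the first cohomology of a finite cover.

The idea of the proof is to replace the Franks--Manning conjugacy by the Albanese map, and to induct on its fibers. There are three steps.

First, we show that invariant continuous sections of smooth bundles are smooth. At a periodic point, a Lyapunov exponent has dense image, and this produces a continuous symmetry, as in Furstenberg's argument \cite{Fu}. Because of Jordan blocks the symmetry may exist only along a curve. Ledrappier's invariance principle \cite{Le} organizes these curves into parallel families.

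Second, we show that the action on $H^1$ is hyperbolic. For a single Anosov diffeomorphism this is a problem going back to Hirsch \cite{Hi}. Our proof compares the jumps of an entropy and of a variance across a Lyapunov hyperplane, and uses the Gelfond--Schneider theorem.

Third, we find a periodic fiber on which the action is again transitive. The argument is modelled on the theory of class degree in symbolic dynamics \cite{AQ}.

\section{Setting and statements}

Manifolds are closed and connected, and everything is $C^\infty$ unless stated otherwise. We put $A=\ZZ^k$ with $k\ge2$, and write $a$ for $\alpha(a)$.

\begin{definition}
The action $\alpha$ is \emph{totally Anosov} if every $a\neq0$ is an Anosov diffeomorphism. It is \emph{transitive} if some $a\ne0$ is topologically transitive. It is \emph{affine} if it is smoothly conjugate to an action by affine maps of an infranilmanifold.
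\end{definition}

From now on $\alpha$ is a transitive totally Anosov action on $M$, and $\dim M=n>0$.

\subsection{Regularity of invariant sections}

\begin{maintheorem}\label{R}
Let $\cB\to M$ be a smooth vector bundle, on which $A$ acts by smooth vector bundle automorphisms covering $\alpha$. Then every continuous $A$-invariant section of $\cB$ is smooth.
\end{maintheorem}

Applying this to the projections in $\operatorname{End}(TM)$, we see that the stable and unstable distributions of all elements are smooth.

\subsection{The Albanese fibration}

\begin{maintheorem}\label{Alb}
Every $a\neq 0$ acts hyperbolically on $H_1(M;\RR)$. If $d=b_1(M)>0$, there is a smooth submersion $\varphi:M\to\TT^d$ with connected fibers which intertwines $\alpha$ with an affine action. Moreover, there is a periodic point $b\in\TT^d$ such that $\varphi^{-1}(b)$ is a point, or the stabilizer of $b$ acts on $\varphi^{-1}(b)$ by a transitive totally Anosov action.
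\end{maintheorem}

\begin{maincoro}\label{C}
\begin{enumerate}
\item Every finite cover of $M$ has $b_1\le n$.
\item If some finite cover of $M$ has $b_1\ge n-3$, then $\alpha$ is affine.
\item All transitive totally Anosov actions are affine if and only if every manifold carrying one has a finite cover with $b_1>0$.
\end{enumerate}
\end{maincoro}

A homeomorphism commuting with an affine Anosov map is affine. So the classification statements also apply to any $\ZZ^k$ action which merely contains a transitive totally Anosov $\ZZ^2$ action.

\section{Preliminaries}

\subsection{Weyl chambers}\label{ss:ch}
Let $f\in A$ be transitive, and let $\mu$ be its measure of maximal entropy. This measure is unique, ergodic and fully supported, and has local product structure \cite{Bo}. By uniqueness it is $A$-invariant. Hence every nontrivial element has full nonwandering set, and so is transitive and mixing, with minimal stable and unstable foliations.

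A periodic point of $f$ has a finite $A$-orbit. Therefore a finite index subgroup of $A$ lifts to any given finite cover. The lifted action is totally Anosov, and it is transitive because it preserves a fully supported measure.

Since every $a\ne0$ is Anosov, we have the following.

\medskip\noindent$(*)$\quad\emph{Every Lyapunov functional of every ergodic $A$-invariant measure is injective on $A$. In particular, its values on any finite index subgroup are dense in $\RR$.}\medskip

The Weyl chambers are the components of the complement in $\RR^k$ of the kernels of the Lyapunov functionals of $\mu$. Two elements of one chamber have the same stable and unstable distributions almost everywhere, and hence everywhere.

\subsection{Results used}
\emph{The invariance principle} \cite{Le}. Let $T$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\xi$ be a measurable partition such that $T^{-1}\xi$ is coarser than $\xi$ and $\bigvee_{j\ge0}T^j\xi$ is the partition into points. Consider a linear cocycle over $T$ given by a $\xi$-measurable matrix function $L$, with $\log\|L^{\pm1}\|$ integrable and with all Lyapunov exponents equal. Then every invariant measure of the projective cocycle which projects to the base measure has $\xi$-measurable conditional measures.

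\emph{Entropy} \cite{Hu,BRW}. For an ergodic $A$-invariant measure $\nu$ there are constants $\gamma_\chi\geq 0$ such that
\begin{equation}\label{ent}
h_\nu(a)=\sum_\chi\gamma_\chi\max(\chi(a),0).
\end{equation}
Here $\chi$ runs over representatives of the classes of positively proportional Lyapunov functionals. If a strong unstable foliation of $a$ is a sum of coarse Lyapunov foliations, the entropy along it is the corresponding partial sum. If this equals $h_\nu(a)$, then the conditional measures on unstable plaques coincide with those on strong unstable plaques \cite{LX}.

\emph{The Gelfond--Schneider theorem.} A quotient of two nonzero logarithms of positive algebraic numbers is rational or transcendental.

\emph{Exponential polynomials.} An exponential polynomial of order at most $D$ is a solution on $\RR$ of a nontrivial linear differential equation with constant coefficients, of order at most $D$. These functions form a set closed under locally uniform limits: normalize the coefficients and pass to the limit in the sense of distributions.

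\section{Polynomials along unstable leaves}\label{s:poly}

Fix $\cB$ and a continuous invariant section $\sigma$. Use a metric adapted to $f$, and let $B(x)$ be the unit ball of $W^u(x)$. Let $\lambda>0$ be such that, along unstable leaves, $f^{-j}$ and its derivatives of each order are $O(e^{-\lambda j})$.

\subsection{Normal coordinates}
Let $\psi$ be a smooth function on a leaf $W=W^u(x)$, or a smooth section of $\cB^*$ along it. We write $\psi\in\cP_s(W)$ if
\[
\limsup_{j\to\infty}\tfrac1j\log\|(f^j)^*\psi\|_{C^r(B(f^{-j}x))}\le s\qquad\text{for all }r .
\]
These spaces depend only on the leaf, and $A$ permutes them.

Let $w_1>\dots>w_l>0$ be the unstable exponents of $(f,\mu)$, with multiplicities $d_i$. Let $v_1,\dots,v_m$ be the exponents of $\cB$, repeated according to multiplicity. Take variables $z_i\in\RR^{d_i}$ of degree $w_i$ and symbols $e_i$ of degree $v_i$. Put $s_0=\max(w_1,v_1,\dots,v_m)$. Fix $\eta\in(0,1)$ smaller than a third of every gap between distinct degrees of monomials $z^\beta$, $z^\beta e_i$ of degree at most $s_0+1$.

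\begin{definition}
A \emph{system} on $W$ is a diffeomorphism $z:W\to\prod\RR^{d_i}$ together with a frame $(e_i)$ of $\cB^*|_W$, such that for each degree $s\le s_0$ the space $\cP_{s+\eta}(W)$ is spanned by the monomials of degree at most $s$. It is \emph{centered} at $z^{-1}(0)$. The \emph{expression} of $\sigma$ in the system is the continuous map $\Phi=(e_i(\sigma))_i\circ z^{-1}$.
\end{definition}

Translating the coordinates gives another system. Any change of system has the triangular form
\begin{equation}\label{tri}
z_i\mapsto L_iz_i+p_i(z_{i+1},\dots,z_l),
\end{equation}
and multiplies the frame by a polynomial matrix. The degrees of these polynomials, and of those defining the inverse change, are bounded independently of $W$. Elements of $A$ carry systems to systems.

\begin{lemma}\label{sys}
Let $x$ be $\mu$-typical, or a periodic point whose exponents on $E^u$ and $\cB$ are close enough to those of $\mu$. Then $W^u(x)$ has a system. There is a constant $D$, independent of $x$, such that in every system $|\Phi(z)|=O((1+|z|)^D)$.
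\end{lemma}

\begin{proof}
These are the non-stationary normal forms, see \cite{KS17}. We recall a construction, as we need its continuity properties.

Fix a large $N$. Pulling back by $f$ defines a H\"older linear cocycle over $f^{-1}$ on the $N$-jets of functions, and of sections of $\cB^*$, along $W^u$. It is triangular with respect to the order of the jet. Its exponents are therefore the degrees of the monomials of order at most $N$, up to a small error in the periodic case.

Suppose that the pullbacks of a jet at $x$ have norm at most $Ce^{sj}$, where $s\le s_0+1$. Let $T_j$ be the Taylor polynomial of the $j$-th pullback, in an exponential chart at $f^{-j}x$. Then $f_*T_{j+1}-T_j$ has zero $N$-jet at $f^{-j}x$, and its $C^r$ norm is $O(e^{sj})$. So on any fixed ball of $W^u(x)$,
\begin{equation}\label{ext}
\|f^{j+1}_*T_{j+1}-f^j_*T_j\|_{C^r}=O\big(e^{(s+K-(N+1)\lambda)j}\big),
\end{equation}
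where $e^K\geq1$ bounds the action of $f^{\pm1}$ on $\cB$. For large $N$ the sections $f^j_*T_j$ converge, and the same estimate at the points $f^{-j}x$ shows that the limit is in $\cP_s$. Likewise, an element of $\cP_s$ with zero $N$-jet vanishes. Thus $\cP_s$ is identified with a member of the Oseledets filtration of the jets.

Choose $z_i\in\cP_{w_i+\eta/2}$ with independent differentials, and $e_i\in\cP_{v_i+\eta/2}$ with independent values, adapted to the Oseledets filtrations at $x$. The monomials of degree at most $s$ lie in $\cP_{s+\eta}$ and have independent jets, so they span it by a dimension count.

Make such choices along the backward orbit, with tempered bounds. In these coordinates $f^{-1}$ is a triangular polynomial automorphism whose diagonal blocks have exponents close to $-w_i$. It follows, as in \cite{KS17}, that $z$ is a global diffeomorphism, that $(e_i)$ is a global frame, and that $z(f^jB(f^{-j}x))$ contains a Euclidean ball of radius $ce^{jw_l/2}$. As $\sigma$ is bounded and invariant, $e_i(\sigma)=O(e^{(s_0+1)j})$ on $f^jB(f^{-j}x)$. This gives the growth bound.
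\end{proof}

In particular, if $\Phi$ is polynomial on an affine subspace, its degree there is at most $D$.

\subsection{Approximation by periodic points}

\begin{lemma}\label{close}
For $\mu$-almost every $x$ there are periodic points $q_\nu\to x$, whose leaves have systems, with the following properties.
\begin{enumerate}
\item Every system centered at $x$ is a limit of systems centered at $q_\nu$.
\item For each $\nu$, every system centered at $q_\nu$ is a limit of systems on leaves $W^u(f^jx)$, $j\geq0$.
\end{enumerate}
In both cases the expressions of $\sigma$ converge locally uniformly.
\end{lemma}

\begin{proof}
We use the closing argument of \cite{Ka} for the jet cocycle. Fix $\varepsilon$ small compared with $\eta$, and with the product of the hyperbolicity rate and the H\"older exponent. Almost every $x$ lies in a compact set on which the Oseledets splitting and the $\varepsilon$-Lyapunov norms are continuous, and has returns $f^{-N_\nu}x\to x$ inside that set. Close these orbit segments to get periodic points $q_\nu$.

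The orbit of $q_\nu$ follows the segment at distance $o(1)e^{-c\min(j,N_\nu-j)}$. The Lyapunov norms along the segment are comparable to the given norm up to $Ce^{\varepsilon\min(j,N_\nu-j)}$. In Lyapunov frames, the cocycle along $q_\nu$ is therefore an $o(1)$ perturbation of the block diagonal cocycle along the segment. This includes the step where the segment closes up.

Consequently there are invariant cones around the Oseledets subspaces, and the exponents at $q_\nu$ are within $O(\varepsilon)$ of those of $\mu$. The jets of $\cP_{s+\eta}(W^u(q_\nu))$ converge to those of $\cP_{s+\eta}(W^u(x))$, and their pullbacks satisfy a growth bound uniform in $\nu$. By \eqref{ext} the sections themselves converge, with all derivatives, on balls of any radius. Approximate the coordinates and the frame at $x$ by elements of these spaces. The approximations differ from a system at $q_\nu$ by a triangular change with invertible diagonal, so they form a system. This proves (1).

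For (2), put $y=W^u_{\rm loc}(x)\cap W^s_{\rm loc}(q_\nu)$. Its orbit follows that of $x$ in the past and that of $q_\nu$ in the future, so the same cones are invariant along all of it. As $j\to\infty$, the past of $f^{jN_\nu}y$ follows that of $q_\nu$ for longer and longer. The subspaces of jets determined by these pasts thus converge to those at $q_\nu$, with uniform growth bounds. Conclude as before, noting that $f^{jN_\nu}y\in W^u(f^{jN_\nu}x)$.

The last assertion follows from the continuity of $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{R}}

We prove the following by induction on $j$. The case $j=0$ is empty.

\medskip\noindent$(I_j)$\quad\emph{For almost every $x$, the expression of $\sigma$ on $W^u(x)$ is polynomial in $(z_1,\dots,z_j)$ for each fixed value of the remaining variables.}\medskip

Assume $(I_{j-1})$. By \eqref{tri}, the space $Z$ of translations of the variable $z_j$ is intrinsically attached to the leaf. Let $S\subset Z$ consist of those $v$ for which $\Phi$ is polynomial on every affine subspace parallel to $\RR^{d_1}\times\dots\times\RR^{d_{j-1}}\times\RR v$. The degrees are bounded by $D$, so $S$ is a linear subspace. It is independent of the system and equivariant, and its dimension is constant almost everywhere. We must show that $\bar Z=Z/S$ is zero. Suppose it is not.

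From now on we use systems in which $z_j=(z',u)$, where $z'$ is a coordinate along $S$ and $u\in\bar Z$. Put $\zeta=(z_1,\dots,z_{j-1},z')$. On the slice $z_{j+1}=\dots=z_l=0$ we have
\[
\Phi=\sum_{|\beta|\le D}\zeta^\beta\,\Phi_\beta(u).
\]
We call the scalar components of the $\Phi_\beta$ the \emph{coefficients}. They are continuous functions of polynomial growth on $\bar Z$. In another system with the same center, the new coefficients are combinations of the old ones with polynomial factors of bounded degree.

\subsection{Symmetry at periodic points}
Fix a large integer $D_1$, specified below. For $y$ on a typical leaf, let $R(y)$ be the set of pairs $(P,[Y])$ with the following properties:
\begin{itemize}
\item $P\subset\bar Z$ is a subspace of dimension $1$ or $2$, and $Y\in\operatorname{End}(P)$ is nonzero and taken up to scale;
\item for every system centered at $y$, every coefficient $\psi$ and every $p\in P$, the function $t\mapsto\psi(e^{tY}p)$ is an exponential polynomial of order at most $D_1$.
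\end{itemize}
The sets $R(y)$ are compact and $f$-equivariant, and they depend measurably on $y$. Their graph over each leaf is closed, as one sees by translating systems.

\begin{lemma}\label{ruled}
For a suitable $D_1$, the set $R(x)$ is nonempty for almost every $x$.
\end{lemma}

\begin{proof}
Take $q=q_\nu$ from Lemma \ref{close}. Limits of polynomials of degree at most $D$ are polynomials. So by part (2) of that lemma, the polynomiality in $(I_{j-1})$ holds on $W^u(q)$, and $\dim S(q)\ge\dim S(x)$. By part (1), every limit of the $S(q_\nu)$ is contained in $S(x)$. Hence $S(q_\nu)\to S(x)$, and the systems in part (1) can be chosen of the form above.

The stabilizer $A_q$ has finite index in $A$ and acts by changes of system centered at $q$. It preserves $S(q)$ and the slice through $q$, and acts linearly on $u$. Since $\sigma$ is invariant, for each coefficient $\psi$ and each $a\in A_q$ the function $\psi\circ a$ is a combination of coefficients with polynomial factors in $u$. Their degrees are bounded independently of $a$ and $q$. So the $A_q$-translates of $\psi$ span a space of dimension at most some uniform constant $D_1$.

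Let $P\subset\bar Z(q)$ be a minimal nonzero $A_q$-invariant subspace. It is a real or complex line, on which $A_q$ acts by a character $\rho$. The function $\log|\rho|$ is a Lyapunov functional of the orbit of $q$. By $(*)$, the closure of $\rho(A_q)$ contains a nontrivial one-parameter group $e^{tY}$. The span of the translates of $\psi|_P$ is finite-dimensional, hence closed, and hence invariant under $e^{tY}$. Therefore $t\mapsto\psi(e^{tY}p)$ is an exponential polynomial of order at most $D_1$.

The pair $(P,[Y])$ does not depend on the system. Let $\nu\to\infty$ along a subsequence on which these pairs converge. By Lemma \ref{close}(1), the limit belongs to $R(x)$.
\end{proof}

\subsection{Parallel families}

\begin{lemma}\label{par}
Let $Q(y)$ be a measurable equivariant family of nonempty compact subsets of the projective space of a tensor power of $\bar Z$, whose graph over each leaf is closed. Then there is an $f$-invariant probability $\hat\mu$ on the graph of $Q$, projecting to $\mu$, whose conditional measures $\hat\mu_y$ are almost everywhere constant along unstable leaves. For any such measure and almost every $x$,
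\[
\operatorname{supp}\hat\mu_x\subset Q(y)\qquad\text{for all }y\in W^u(x).
\]
\end{lemma}

\begin{proof}
An invariant measure on the graph exists by the usual averaging argument. Let $\xi$ be the partition into unstable plaques of a Markov partition.

The dual $Z^*$ is the quotient of the functions in $\cP_{w_j+\eta}$ by those depending only on $z_{j+1},\dots,z_l$. Give it the quotient of the supremum norm on $\xi(x)$. This norm is $\xi$-measurable, and so is the resulting cocycle over $f^{-1}$.

Since $f\xi(f^{-1}x)\supset\xi(x)$, the map $Z^*(f^{-1}x)\to Z^*(x)$ has norm at most $1$. The logarithm of its determinant is therefore nonpositive. It is also measurably cohomologous to an integrable function, because the cocycle is measurably conjugate to the dual of $Df$ on the Oseledets space of exponent $w_j$. So it is integrable. It follows that the cocycle and its inverse are log-integrable and that all their exponents are equal. The same holds for $\bar Z$ and its tensor powers.

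The invariance principle, with $T=f^{-1}$, shows that $\hat\mu_y$ is $\xi$-measurable. By invariance it is almost everywhere constant on the sets $f^i\xi(f^{-i}x)$, which exhaust the leaf. The conditional measures of $\mu$ have full support in the leaves. So the inclusion holds for a dense set of $y$, and then for all $y$ by closedness.
\end{proof}

By ergodicity we may fix the dimension of $P$ in the definition of $R$. For dimension $1$ the pair $(P,[Y])$ is a point of $\mathbb P(\bar Z)$. For dimension $2$, choose a basis $p_1,p_2$ of $P$ and associate to the pair the class of
\[
(p_1\wedge p_2)\otimes(Yp_1\otimes p_2-Yp_2\otimes p_1).
\]
This is an equivariant embedding in $\mathbb P(\bar Z^{\otimes4})$. So Lemma \ref{par} gives, on almost every leaf, one pair $(P,[Y])$ which belongs to $R(y)$ for \emph{every} $y$ in the leaf.

We now send the center to infinity. Choose $p\in P$ with $v=Yp\ne0$, and fix a system centered at any point $y$ of the leaf. Translate it so that its center is at $u=-Tp$. We find that each coefficient is an exponential polynomial of order at most $D_1$ along the curve
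\[
u(t)=-Tp+Te^{tY/T}p .
\]
As $T\to\infty$ these curves converge to $u(t)=tv$.

Let $R'(y)$ be the set of $[v]\in\mathbb P(\bar Z)$ such that, in every system centered at $y$, all coefficients are exponential polynomials of order at most $D_1$ on the line $\RR v$. We have shown that it is nonempty. Let $\hat\mu$ be the measure which Lemma \ref{par} gives for $R'$.

The coefficients have polynomial growth, so only purely imaginary exponents occur in these exponential polynomials. Let $\omega(y,[v])$ be the largest modulus of such an exponent when $\|v\|=1$, and zero if all coefficients vanish on the line. It is finite and does not depend on the system. Moreover, almost everywhere,
\[
\omega(f^iy,[f^iv])=\omega(y,[v])/\|f^iv\|\longrightarrow0 .
\]
By Poincar\'e recurrence, $\omega=0$ almost everywhere for $\hat\mu$.

Thus $\hat\mu$ is carried by the closed subfamily of directions along which all coefficients are polynomials, necessarily of degree at most $D$. By the last assertion of Lemma \ref{par}, on almost every leaf a single nonzero $v\in\bar Z$ has this property at all points. A lift of $v$ to $Z$ then belongs to $S$, a contradiction. This proves $(I_j)$.

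\subsection{Uniform smoothness}
By $(I_l)$, the section $\sigma$ is smooth on almost every unstable leaf. Write $|\sigma|_{r,y}$ for its $C^r$ norm on $B(y)$.

Fix $r$ with $r\lambda>K$ and differentiate the identity $\sigma=f^N_*\sigma$ along the leaf $r$ times. The coefficient of the derivative of order $r$ on the right is $O(e^{(K-r\lambda)N})$. Taking $N$ large and interpolating the lower derivatives, we get
\[
|\sigma|_{r,y}\le\tfrac12|\sigma|_{r,f^{-N}y}+C_r\|\sigma\|_{C^0}.
\]
For typical $x$, recurrence shows that the $C^r$ norm of $\sigma$ on the ball of radius $2$ about $f^{-iN}x$ is bounded along a subsequence. Iterating the inequality gives $|\sigma|_{r,y}\le2C_r\|\sigma\|_{C^0}$ for all $y\in W^u(x)$.

This leaf is dense and $\sigma$ is continuous, so $\sigma$ is uniformly smooth along all unstable leaves. The same argument for $f^{-1}$ gives uniform smoothness along stable leaves. By Journ\'e's lemma \cite{Jo}, $\sigma$ is smooth. \qed

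\section{The action on first cohomology}

\begin{prop}\label{H1}
No eigenvalue character of $A$ on $H^1(M;\CC)$ has modulus identically $1$.
\end{prop}

Suppose that $\rho$ is such a character. Its values are algebraic, and it has a nonzero eigenvector $\theta:\pi_1(M)\to\CC$ with algebraic values. Pass to a finite index subgroup so that $A$ has a fixed point and $\rho(A)$ is torsion free. Then the action lifts to the universal cover $\tilde M$, and the closure $G$ of $\rho(A)$ is either trivial or the unit circle. In the first case take $\theta$ real. Call $a\neq0$ \emph{generic} if $\rho(a)$ generates a dense subgroup of $G$.

\subsection{A pressure function}
Choose a smooth $u:\tilde M\to\CC$ with $u\circ\gamma=u+\theta(\gamma)$ for all deck transformations $\gamma$. Let $A$ act on $M\times G$ by $a(x,\tau)=(ax,\rho(a)\tau)$. The formula
\[
c(a,x,\tau)=\operatorname{Re}\frac{u(a\tilde x)}{\rho(a)\tau}-\operatorname{Re}\frac{u(\tilde x)}{\tau}
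\]
does not depend on the lift $\tilde x$, and defines a smooth additive cocycle. Let $P(a,t)$ be the topological pressure of $a$ on $M\times G$ with potential $tc(a,\cdot)$.

Averaging an $a$-invariant measure over $A$ does not change the integral of $c(a,\cdot)$. It does not decrease the entropy, which is affine and upper semicontinuous. Hence
\[
P(a,t)=\sup_\nu\Big(h_\nu(a)+t\int c(a,\cdot)\,d\nu\Big),
\]
the supremum being over ergodic $A$-invariant measures. By \eqref{ent} and Ruelle's inequality, $P(\cdot,t)$ extends to a continuous, convex, positively homogeneous function on $\RR^k$.

Fix a generic $a$ and a Markov partition for it with small rectangles $R_i$. Choose lifts $\tilde R_i$. For each allowed transition, let $\gamma_{ij}$ be the deck transformation such that $a\tilde R_i$ crosses $\gamma_{ij}\tilde R_j$, and put $\theta_{ij}=\theta(\gamma_{ij})$. On the symbolic space, $c(a,\cdot)$ differs by a bounded coboundary from $\operatorname{Re}(\theta_{i_0i_1}/\rho(a)\tau)$.

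It follows that $P(a,t)$ is the growth rate of products, along the rotation by $\rho(a)$, of the matrices with entries
\[
\exp\big(t\operatorname{Re}(\theta_{ij}/\rho(a)\tau)\big)
\]
at allowed transitions and $0$ elsewhere. These matrices have a fixed primitive pattern of zeros, so the logarithm of the norm of the product is additive up to a bounded error. By unique ergodicity of the rotation, the growth rate is attained uniformly in $\tau$.

\begin{lemma}\label{lin}
On each Weyl chamber $\mathcal C$, the function $P(\cdot,t)$ is the restriction of a linear functional $P_{\mathcal C}(\cdot,t)$.
\end{lemma}

\begin{proof}
All elements of $\mathcal C$ have the same unstable foliation. Let $B(x)$ denote its unit balls. For generic $a\in\mathcal C$ put
\[
Z_j(a;x,\tau)=\sum_y e^{tc(ja,y,\tau)},
\]
where the points $a^jy$ form a maximal $1$-separated subset of $a^jB(x)$. Every unit ball is covered by boundedly many Markov plaques, and a fixed iterate of it contains a plaque in each rectangle. So $Z_j$ is comparable to the norm of the matrix product above, and $\frac1j\log Z_j\to P(a,t)$ uniformly in $(x,\tau)$. The radius of the ball affects $Z_j$ only by a bounded factor.

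Let $a,b,a+b\in\mathcal C$ be generic. Cover $a^jB(x)$ by the unit balls about the points $a^jy$, and apply $b^j$. The function $c(ja,\cdot,\tau)$ has bounded oscillation on the preimages of these balls. Hence
\[
Z_j(a+b;x,\tau)\asymp\sum_ye^{tc(ja,y,\tau)}\,Z_j(b;a^jy,\rho(a)^j\tau).
\]
Therefore $P(a+b,t)=P(a,t)+P(b,t)$. The lemma follows by homogeneity and continuity.
\end{proof}

\begin{lemma}\label{var}
For generic $a$, the function $P(a,\cdot)$ is smooth, $e^{P(a,0)}$ is algebraic, and $V(a)=\partial_t^2P(a,0)$ is algebraic and strictly positive.
\end{lemma}

\begin{proof}
The number $e^{P(a,0)}$ is the Perron eigenvalue of the transition matrix. The measure of maximal entropy is a Markov measure, whose stochastic matrix $\Pi$ has algebraic entries. Products of the matrices above contract the positive cone uniformly, so $P(a,t)$ is analytic in $t$ \cite{Ru}. Its second derivative at $0$ is the asymptotic variance of the potential for the Markov measure, averaged over $\tau$.

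Write $\rho=\rho(a)$. There are algebraic numbers $\psi_i$ and $\kappa$ such that
\[
\Delta_{ij}=\theta_{ij}-\kappa-\psi_j+\rho\psi_i\quad\text{satisfies}\quad\sum_j\Pi_{ij}\Delta_{ij}=0\ \text{ for all }i .
\]
Indeed, if $\rho\ne1$ then $\Pi-\rho$ is invertible and we take $\kappa=0$. If $\rho=1$ we take for $\kappa$ the mean of $\theta_{ij}$. The $\Delta_{ij}$ are martingale increments. So $V(a)$ equals the mean of $|\Delta_{ij}|^2$ when $G$ is trivial, and half of it otherwise. In particular $V(a)$ is algebraic.

Suppose $V(a)=0$, so that all $\Delta_{ij}$ vanish. Define $U$ almost everywhere on $\tilde M$ by $U=\theta(\gamma)-\psi_i$ on $\gamma\tilde R_i$. Then $U\circ a=\rho U+\kappa$. Since $|\rho|=1$, the quantity $|U(x)-U(y)|$ is preserved by $a$. Two typical points of one stable or unstable leaf have iterates in a common lifted rectangle, so $U$ takes the same value at both. By local product structure and connectedness, $U$ is almost everywhere constant. But $U\circ\gamma=U+\theta(\gamma)$, which contradicts $\theta\ne0$.
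\end{proof}

\subsection{Crossing a Lyapunov hyperplane}
Let $\mathcal C,\mathcal C'$ be chambers sharing a face in $\ker\chi$. By continuity,
\begin{equation}\label{jump}
P_{\mathcal C}(a,t)-P_{\mathcal C'}(a,t)=p(t)\chi(a)
\end{equation}
for some function $p$, which is smooth by Lemma \ref{var}.

\begin{lemma}\label{corner}
We have $p(0)\ne0$.
\end{lemma}

\begin{proof}
The function $h=P(\cdot,0)$ is the topological entropy, and it is even. Replacing both chambers by their negatives if necessary, we may assume that $\chi$ is a Lyapunov functional positive on $\mathcal C$.

Let $\nu$ be the measure of maximal entropy of some element of $\mathcal C$. It is $A$-invariant and fully supported, so it has the same Lyapunov half-spaces as $\mu$. The convex function $h_\nu$ is at most $h$, with equality at a point of the open cone $\mathcal C$, on which $h$ is linear. Hence $h_\nu=h$ on $\mathcal C$, and $\nu$ is the measure of maximal entropy of every element of $\mathcal C$.

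Take $a\in\mathcal C$ close in direction to an interior point of the common face. The exponents positively proportional to $\chi$ are then the smallest positive exponents of $a$. If $\gamma_\chi=0$ in \eqref{ent}, the entropy of $a$ equals its entropy along a strong unstable foliation of smaller dimension. By \cite{LX}, the conditional measures on unstable plaques are then carried by strong unstable plaques. This is impossible, since they have full support.

So $\gamma_\chi>0$, and $h_\nu$ has a corner along the face. Since $h\ge h_\nu$ with equality on $\mathcal C$, the function $h$ has one as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{H1}]
The generic elements of any chamber span $\mathbb Q^k$. So by Lemma \ref{var} and \eqref{jump}, for every $a\in A$ the number $p(0)\chi(a)$ is the logarithm of a positive algebraic number, and $p''(0)\chi(a)$ is algebraic.

Take independent $a,b\in A$. By $(*)$, the quotient $\chi(a)/\chi(b)$ is irrational. By Lemma \ref{corner} and the Gelfond--Schneider theorem, it is transcendental. Hence $p''(0)=0$.

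Thus the linear functionals $\partial_t^2P_{\mathcal C}(\cdot,0)$ agree for adjacent chambers, and so for all chambers. This gives $V(-a)=-V(a)$ for generic $a$, contradicting the positivity in Lemma \ref{var}.
\end{proof}

\section{The Albanese fibration and the classification}

\subsection{Proof of Theorem \ref{Alb}}
Assume $d=b_1(M)>0$, and let $\TT^d$ be the quotient of $H_1(M;\RR)$ by the integral classes. Let $L_a$ be the automorphism of $\TT^d$ induced by $a$. By Proposition \ref{H1} we can choose $f\in A$ with $L=L_f$ hyperbolic.

By \cite{Fr} there is a continuous map $\varphi:M\to\TT^d$, inducing the identity on real homology, with $\varphi f=L\varphi$. It is unique up to adding a fixed point of $L$. By uniqueness, $\varphi\circ a-L_a\varphi$ is constant for each $a$. So $\varphi$ intertwines $\alpha$ with an affine action.

\begin{lemma}\label{subm}
The map $\varphi$ is a smooth submersion with connected fibers.
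\end{lemma}

\begin{proof}
Pass to a finite index subgroup with a fixed point, lift it to $\tilde M$, and translate $\varphi$ so that its lift satisfies $\tilde\varphi\circ a=L_a\tilde\varphi$. Let $\cB$ be the quotient of $\tilde M\times\RR^d\times\RR$ by the action
\[
\gamma(x,v,s)=(\gamma x,\,v+s[\gamma],\,s)
\]
of $\pi_1(M)$. The subgroup acts on $\cB$ by $(x,v,s)\mapsto(ax,L_av,s)$, and $x\mapsto(x,\tilde\varphi(x),1)$ is a continuous invariant section. By Theorem \ref{R}, $\varphi$ is smooth.

By equivariance, $D\varphi$ maps $E^s$ and $E^u$ into the stable and unstable subspaces of $L$. Suppose that a linear functional $\ell$ on $\RR^d$ vanishes on the image of $D_x\varphi$. Write $\ell=\ell^++\ell^-$, where $\ell^+$ vanishes on the stable subspace and $\ell^-$ on the unstable subspace. Then both closed forms $\ell^\pm\circ D\varphi$ vanish at $x$.

The form $\ell^+\circ D\varphi$ vanishes on $E^s$. By Cartan's formula it is invariant under all vector fields tangent to the smooth distribution $E^s$. It therefore vanishes along the dense leaf $W^s(x)$, and so identically. Its cohomology class is $\ell^+$, so $\ell^+=0$. Similarly $\ell^-=0$. Hence $\varphi$ is a submersion. Its fibers are connected because $\pi_1(M)\to\ZZ^d$ is onto.
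\end{proof}

For each $a\neq0$, the surjection $D\varphi$ maps $E^s_a$ and $E^u_a$ into the contracting and expanding subspaces of $L_a$. So $L_a$ is hyperbolic, and $\ker D\varphi$ is the sum of its intersections with $E^s_a$ and $E^u_a$. In particular, if the fibers have positive dimension, the stabilizer of a periodic point $b$ acts on $F_b=\varphi^{-1}(b)$ by a totally Anosov action. The next lemma completes the proof of Theorem \ref{Alb}.

\begin{lemma}\label{trans}
There is a periodic point $b$ such that some power of $f$ preserves $F_b$ and is transitive on it.
\end{lemma}

\begin{proof}
Call two periodic points of a periodic fiber equivalent if, inside the fiber, the unstable manifold of each meets the stable manifold of the other. The closures of the classes are the mixing pieces of the spectral decomposition. Choose $b$ so that their number $r$ is minimal. Let $g$ be a power of $f$ which preserves $F_b$ and each piece $\Lambda_1,\dots,\Lambda_r$.

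If $r=1$, then $g$ is transitive on $F_b$. Suppose $r\ge2$. As $F_b$ is connected, it contains an orbit going from one piece to another, say from $\Lambda_1$ to $\Lambda_2$.

Fix a small $\delta$. The constants in $O(\delta)$ below depend only on $g$ and $\varphi$. Since $g$ is transitive on $M$, there is an orbit segment $y,\dots,g^\ell y$ which starts within $\delta$ of $\Lambda_2$ and ends within $\delta$ of $\Lambda_1$. For large $m$, consider the periodic sequence in $\TT^d$ whose period consists of $m$ copies of $b$ followed by $\varphi(y),\dots,\varphi(g^{\ell-1}y)$. It is an $O(\delta)$-pseudo-orbit, so it is shadowed by the orbit of a periodic point $b'$.

Let $x\in F_{b'}$ be periodic. The points $x,\dots,g^mx$ are $O(\delta)$-close to an $O(\delta)$-pseudo-orbit in a fixed finite $\delta$-net of $F_b$. For large $m$ this pseudo-orbit contains a loop, so by the closing lemma it comes $O(\delta)$-close to some piece $\Lambda_{i(x)}$. Deleting loops, we obtain $O(\delta)$-pseudo-orbits from $x$ to $\Lambda_{i(x)}$, and from $\Lambda_{i(x)}$ to $g^mx$, whose lengths are bounded independently of $m$. Also, since each piece is mixing, any two of its points are joined in it by $\delta$-pseudo-orbits of all sufficiently large lengths. So we may wait in a piece for any prescribed long time.

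Let $x,x'\in F_{b'}$ be periodic, with $i(x)=i(x')$ or $\{i(x),i(x')\}=\{1,2\}$. We build a pseudo-orbit which agrees with the orbit of $x$ in the past and with the orbit of $x'$ in the future.
\begin{itemize}
\item If $i(x)=i(x')$, go from $x$ to this piece, wait, and leave so as to reach $g^mx'$ at time $m$.
\item If $i(x)=1$ and $i(x')=2$, do the same, passing from $\Lambda_1$ to $\Lambda_2$ on the way.
\item If $i(x)=2$ and $i(x')=1$, go to $\Lambda_2$, wait until time $m$, and follow the orbit of $y$ to $\Lambda_1$. Repeat the cycle $\Lambda_1\to\Lambda_2\to\Lambda_1$, each time in $m+\ell$ steps, until the time is a multiple of the period of $x'$. Then join the orbit of $x'$ as in the first case.
\end{itemize}
In each case the projection to $\TT^d$ stays $O(\delta)$-close to the orbit of $b'$. By expansiveness, the shadowing orbit lies over the orbit of $b'$. It gives a point of $W^u(x)\cap W^s(x')$ in $F_{b'}$.

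So $x$ and $x'$ are equivalent, and $F_{b'}$ has at most $r-1$ classes. This contradicts the choice of $b$.
\end{proof}

\subsection{From the fiber to the manifold}

\begin{lemma}\label{up}
Let $M'$ be a finite cover of $M$ with $b_1(M')>0$. Suppose that a fiber $F$ of the fibration $M'\to\TT^d$ in Theorem \ref{Alb} is a point or is homeomorphic to an infranilmanifold. Then $\alpha$ is affine.
\end{lemma}

\begin{proof}
The manifold $M'$ is aspherical, and $\Gamma=\pi_1(M')$ is an extension of $\ZZ^d$ by the virtually nilpotent group $\pi_1(F)$. So $\Gamma$ is virtually polycyclic. It has a characteristic finite index subgroup $\Gamma_0$ whose intersection $\Gamma_1$ with $\pi_1(F)$ is torsion free and nilpotent.

The group $\Gamma_0/\Gamma_1\cong\ZZ^d$ acts on $H_1(\Gamma_1;\CC)$. A power of $f$ with a fixed point induces an automorphism of $\Gamma_0$ which preserves $\Gamma_1$, and so permutes the finitely many eigenvalue characters of this action. Each character is therefore trivial on $(L^N-1)\ZZ^d$ for some $N$. This subgroup has finite index, because $L$ is hyperbolic. Thus a finite index subgroup of $\Gamma_0$ acts unipotently on $H_1(\Gamma_1;\CC)$, and hence on all quotients of the lower central series of $\Gamma_1$. It follows that $\pi_1(M)$ is virtually nilpotent.

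A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold in dimensions at least $4$ \cite{FH,FQ}. In smaller dimensions $M$ is a torus by \cite{Fr,Ne}. By \cite{Fr,Ma}, $\alpha$ is topologically conjugate to an affine action, and every nontrivial element has hyperbolic linear part. Since $k\geq2$, this affine action has no rank one factor. By \cite[Theorem 1.1 and Corollary 1.2]{RW}, an Anosov action on a manifold homeomorphic to an infranilmanifold, whose linearization has no rank one factor, is smoothly conjugate to that linearization.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{B}]
We induct on $n$. If every finite cover of $M$ has $b_1=0$, take $F=M$. Otherwise choose a finite cover $M'$ with $b_1(M')>0$, and lift a finite index subgroup of $A$ to it as in \S\ref{ss:ch}. Let $F_b$ be the fiber given by Theorem \ref{Alb}.

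If $F_b$ is a point, or if the action on it is affine, then $\alpha$ is affine by Lemma \ref{up}. Otherwise the inductive hypothesis, applied to $F_b$, gives a manifold $F$ satisfying (1) and (3), and satisfying (2) relative to $F_b$. By the homotopy exact sequence of $F_b\to M'\to\TT^d$, the group $\pi_1(F_b)$ embeds in $\pi_1(M)$ and the higher homotopy groups agree. So (2) holds relative to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Infranilmanifolds are aspherical and have virtually nilpotent fundamental groups, so the conditions are necessary. Conversely, assume that they hold and that $\alpha$ is not affine. The manifold $F$ of Theorem \ref{B} is then closed, aspherical and of positive dimension. So $\pi_1(F)$ is an infinite finitely generated subgroup of $\pi_1(M)$. It therefore has a finite index subgroup mapping onto $\ZZ$, contrary to (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
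Part (1) holds because the Albanese map of each finite cover is a submersion. In (2) we may assume $n\geq4$, since otherwise $M$ is a torus \cite{Fr,Ne} and has $b_1=n$. The periodic fibers then have dimension at most $3$, so they are points or tori by \cite{Fr,Ne}, and Lemma \ref{up} applies. For (3), every infranilmanifold is finitely covered by a nilmanifold, which has $b_1>0$. The converse is Theorem \ref{B}.
\end{proof}

\end{document}
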